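\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\Hh}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Weak type estimates for free Hilbert transforms]
{Weak type estimates for free Hilbert transforms and the Kuhn--Steger conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M$ be an amalgamated free product of tracial von Neumann algebras.
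We prove that the free Hilbert transforms of Mei and Ricard on $\M$ are of weak type $(1,1)$, with a universal constant.
The same holds for all Fourier multipliers on discrete groups that satisfy the noncommutative Cotlar identity.
The proof adapts the normalized intertwiners with which Ma, Shi and Wang studied trace-class perturbations of free semicircular families.
As an application, we prove a conjecture of Kuhn and Steger: an irreducible tempered representation of a finitely generated nonabelian free group either has a unique boundary realization, or has exactly two perfect ones, of which all others are convex combinations.
\end{abstract}

\maketitle

\section{Introduction}

Kolmogorov \cite{Kol} proved that the Hilbert transform on the circle is of weak type $(1,1)$.
By interpolation, this gives the theorem of M.~Riesz on $L^p$ for $1<p<\infty$, with the correct order of growth in $p$.
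Cotlar \cite{Cot} found a second route to the theorem of Riesz, based on a quadratic identity which allows one to pass from $p$ to $2p$.
Kolmogorov's theorem has noncommutative versions for the triangular truncation of matrices \cite{GK} and, by a theorem of Randrianantoanina \cite{Ran}, for finite maximal subdiagonal algebras.
In both cases there is an algebra $\mathcal A$ of analytic elements for which $\mathcal A+\mathcal A^*$ is dense.

On a free group, the sign of an integer is replaced by the first letter of a reduced word.
Motivated in part by a question of Ozawa \cite{Oza}, Mei and Ricard \cite{MR} proved that the resulting Fourier multipliers, and their analogues on amalgamated free products, are bounded on $L^p$ for $1<p<\infty$.
Their main tool is a noncommutative Cotlar identity.
Gonz\'alez-P\'erez, Parcet and Xia \cite{GPX} extended the method to groups acting on tree-like spaces.
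It gives bounds of order $p^{\log_2(1+\sqrt2)}$ as $p\to\infty$ and leaves open whether Kolmogorov's theorem holds.
To our knowledge, this endpoint problem has remained open even for the free group on two generators.

Let $\{\M_j\}_{j\in\Lambda}$ be von Neumann algebras with faithful normal tracial states which agree on a common von Neumann subalgebra $\B$.
Let $(\M,\tau)$ be their free product with amalgamation over $\B$, and let $E\colon\M\to\B$ be the trace-preserving conditional expectation.
A \emph{reduced word} of length $n\geqslant1$ is a product $x_1\cdots x_n$ with $x_i\in\M_{j_i}$, $E(x_i)=0$ and $j_i\neq j_{i+1}$.
Let $L_j$ be the projection of $L^2(\M)$ onto the closed span of the reduced words with $j_1=j$.
For scalars $\varepsilon_j$ with $|\varepsilon_j|\leqslant1$, the \emph{free Hilbert transform} is
\begin{equation*}
    H_\varepsilon=\sum_{j\in\Lambda}\varepsilon_jL_j.
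\end{equation*}
For a bounded function $m$ on a discrete group $G$, let $T_m$ be the Fourier multiplier $\lambda(g)\mapsto m(g)\lambda(g)$ on $L^2(\mathcal L(G))$.
Following \cite{GPX}, we say that $m$ satisfies the \emph{Cotlar identity} relative to a subgroup $G_0$ if $m$ is invariant under left translation by $G_0$ and
\begin{equation}\label{equ symbol}
    \bigl(m(gh)-m(g)\bigr)\bigl(m(g^{-1})-m(h)\bigr)=0
    \qquad(g\in G\setminus G_0,\ h\in G).
\end{equation}
We write $\|x\|_{1,\infty}=\sup_{t>0}t\,\tau(\chi_{(t,\infty)}(|x|))$.
The following theorem solves the endpoint problem in both settings.

\begin{theorem}\label{thm main}
There is a universal constant $C$ with the following properties.
\begin{enumerate}
\item[(i)] Every free Hilbert transform satisfies
\begin{equation*}
    \|H_\varepsilon x\|_{1,\infty}\leqslant C\|x\|_1\qquad(x\in L^2(\M)).
\end{equation*}
\item[(ii)] If $G$ is a discrete group and $m\in\ell^\infty(G)$ satisfies the Cotlar identity relative to some subgroup, then
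\begin{equation*}
    \|T_mx\|_{1,\infty}\leqslant C\|m\|_\infty\|x\|_1\qquad(x\in L^2(\mathcal L(G))).
\end{equation*}
\end{enumerate}
\end{theorem}

Part (ii) applies to every bounded function of the first letter on a free group of any rank.
Part (i) improves the $L^p$ bounds of \cite{MR} to the optimal order $p^2/(p-1)$; see Corollary~\ref{cor Lp}.
We do not treat the nondiscrete groups which are also allowed in \cite{GPX}.

The idea of the proof comes from the work of Ma, Shi and Wang \cite{MSW} on trace-class perturbations of a free semicircular family.
They build an intertwiner $Y$ for a finite-rank perturbation out of right multiplications and right annihilation operators.
Since $Y^*Y$ lies in the commutant, $Y$ can be normalized without changing its form.
A trace identity comparing $Y^*Y$ with $YY^*$ then keeps the normalized intertwiner from degenerating, and only the trace norm of the perturbation enters this estimate.
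We observe that a free Hilbert transform of a positive element occurs as a coefficient of such an intertwiner, so that a quantitative form of their argument is a weak type inequality.
For one self-adjoint operator, the connection between rank-one perturbations and the Hilbert transform is classical; see \cite{LT}.

We apply Theorem~\ref{thm main} to a problem in representation theory.
Let $\Gamma$ be a finitely generated nonabelian free group, and let $\partial\Gamma$ be the space of infinite reduced words.
A unitary representation $\pi$ of $\Gamma$ is \emph{tempered} if it extends to $C_r^*(\Gamma)$.
A \emph{boundary realization} of $\pi$ consists of a unital representation $\sigma$ of $C(\partial\Gamma)\rtimes\Gamma$ and a $\Gamma$-equivariant isometry $\iota\colon\Hh_\pi\to\Hh_\sigma$ whose range is cyclic for $\sigma(C(\partial\Gamma))$.
It is \emph{perfect} if $\iota$ is onto.
By Stinespring's theorem, the formula
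\begin{equation}\label{equ Psi}
    \Psi(f)=\iota^*\sigma(f)\iota\qquad(f\in C(\partial\Gamma))
\end{equation}
identifies the boundary realizations of $\pi$, up to unitary equivalence, with the convex set $\mathcal C_\pi$ of $\Gamma$-equivariant unital positive maps $C(\partial\Gamma)\to B(\Hh_\pi)$.

Kuhn and Steger \cite{KS} conjectured in 2001 that an irreducible tempered representation has one of three types, described below.
Kuhn, Saliani and Steger \cite{KSS} verified this for multiplicative representations.
Hebisch, Kuhn and Steger \cite{HKS} established duplicity and oddity theorems under a finite trace condition.
Our second theorem proves the conjecture in general.

\begin{theorem}\label{thm boundary}
Let $\pi$ be an irreducible tempered representation of $\Gamma$.
Then exactly one of the following holds.
\begin{enumerate}
\item[(i)] \emph{(Monotony)} $\pi$ has a unique boundary realization, and it is perfect.
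\item[(ii)] \emph{(Oddity)} $\pi$ has a unique boundary realization, and it is not perfect.
\item[(iii)] \emph{(Duplicity)} $\pi$ has exactly two perfect boundary realizations, and $\mathcal C_\pi$ is the segment joining them.
\end{enumerate}
\end{theorem}

Section~\ref{sec pre} collects facts on singular numbers and puts the two Cotlar identities in a common form.
In Section~\ref{sec weak}, we construct and normalize the intertwiner and prove Theorem~\ref{thm main}.
In Section~\ref{sec boundary}, we use the weak type estimate to define the tail of the Hilbert transform of a matrix coefficient.
Theorem~\ref{thm boundary} is proved by treating separately the cases of zero and nonzero tail.

\section{Preliminaries}
\label{sec pre}

In this section and the next, $\M$ is a von Neumann algebra with a faithful normal tracial state $\tau$.
We regard $\M$ as a subspace of $\Hh=L^2(\M)$, with $\langle x,y\rangle=\tau(y^*x)$, and write $R_x\eta=\eta x$ for $x\in\M$ and $\eta\in\Hh$.

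\subsection{Generalized singular numbers}

For an operator $x$ affiliated with $\M$ and $s>0$, let
\begin{equation*}
    \mu_s(x)=\min\{t\geqslant0\colon\tau(\chi_{(t,\infty)}(|x|))\leqslant s\}.
\end{equation*}
We use the following standard facts; see \cite[Section~2]{FK}.
The function $s\mapsto\mu_s(x)$ is nonincreasing, and it vanishes once $s$ is at least the trace of the support of $x$.
We have $\mu_s(x^*)=\mu_s(x)$ and $\mu_s(x^*x)=\mu_s(x)^2$.
If $0\leqslant x\leqslant y$, then $\mu_s(x)\leqslant\mu_s(y)$.
For $a,b\in\M$, we have $\mu_s(axb)\leqslant\|a\|\|b\|\mu_s(x)$ and $\mu_s(a+x)\leqslant\|a\|+\mu_s(x)$.
Moreover,
\begin{equation}\label{equ mu}
    \mu_{s+t}(x+y)\leqslant\mu_s(x)+\mu_t(y),
    \qquad
    \mu_{s+t}(xy)\leqslant\mu_s(x)\mu_t(y).
\end{equation}
Finally, $\|x\|_{1,\infty}=\sup_{s>0}s\mu_s(x)$ and $\|x\|_p^p=\int_0^1\mu_s(x)^p\,ds$.
In particular,
\begin{equation}\label{equ chebyshev}
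    \|x\|_p^p\leqslant s\quad\text{implies}\quad\mu_s(x)\leqslant1.
\end{equation}

\subsection{Cotlar projections}

Let $\B\subseteq\M$ be a von Neumann subalgebra with trace-preserving conditional expectation $E$.
Let $\M_0$ be a weakly dense $*$-subalgebra of $\M$ containing $\B$.
For an orthogonal projection $Q$ on $\Hh$, the \emph{opposite projection} is given by $P(x)=Q(x^*)^*$.
Self-adjointness of $Q$ gives
\begin{equation}\label{equ transpose}
    \tau(P(x)y)=\tau(xQ(y))\qquad(x,y\in\Hh).
\end{equation}

\begin{definition}
We call $Q$ a \emph{Cotlar projection} if it commutes with left multiplication by $\B$, satisfies $Q(1)=0$ and $Q(\M_0)\subseteq\M_0$, and
\begin{equation}\label{equ cotlar}
    PQ(xy)=P(Q(x)y)+Q(xP(y))-Q(x)P(y)+E(Q(x)P(y))
\end{equation}
for all $x,y\in\M_0$.
\end{definition}

The next lemma restates the Cotlar identities of \cite{MR} and \cite{GPX}.
We include the verification.

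\begin{lemma}\label{lem examples}
The following are Cotlar projections.
\begin{enumerate}
\item[(i)] $Q=\sum_{j\in S}L_j$ on an amalgamated free product, for any $S\subseteq\Lambda$.
\item[(ii)] $Q=T_m$, where $m\colon G\to\{0,1\}$ satisfies the Cotlar identity relative to $G_0$ and vanishes on $G_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), let $\M_0$ be the span of $\B$ and the reduced words.
In (ii), let $\B=\mathcal L(G_0)$, and let $\M_0$ be the $*$-algebra generated by $\B$ and $\lambda(G)$ if $G_0$ is finite.
For general $G_0$ we take $\M_0=\mathbb C[G]$ and drop the requirement $\B\subseteq\M_0$, which is not used in any proof below.
In both cases $P$ and $Q$ commute, and only \eqref{equ cotlar} needs proof.

By linearity, we may assume that $x$ and $y$ are reduced words or elements of $\B$ in (i), and group elements in (ii).
Then $Q(x)=\alpha x$ and $P(y)=\beta y$ with $\alpha,\beta\in\{0,1\}$, and \eqref{equ cotlar} becomes
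\begin{equation}\label{equ cotlar-words}
    (P-\beta)(Q-\alpha)\bigl(xy-E(xy)\bigr)=0.
\end{equation}

(i) Let $x$ and $y$ have lengths $k$ and $l$, where elements of $\B$ have length zero.
By symmetry, assume $k\geqslant l$.
If $k=0$, then $xy=E(xy)$.
If $k\geqslant1$, we claim that $xy-E(xy)$ is a sum of reduced words beginning in the same algebra as $x$, so that it is annihilated by $Q-\alpha$.
This is clear if $l=0$ or if $x_k$ and $y_1$ come from different algebras.
Otherwise, write $x_ky_1=(x_ky_1-E(x_ky_1))+E(x_ky_1)$.
The first term gives a reduced word of the required kind.
The second gives a product of words of lengths $k-1$ and $l-1$, and the claim follows by induction.

(ii) Write $xy=\lambda(g)$ and $y=\lambda(h^{-1})$, so that $\alpha=m(gh)$ and $\beta=m(h)$.
If $g\in G_0$, then $xy=E(xy)$.
If $g\notin G_0$, then \eqref{equ cotlar-words} is \eqref{equ symbol}.
\end{proof}

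As in this proof, from now on $\M_0$ is any weakly dense unital $*$-subalgebra of $\M$.
Pairing \eqref{equ cotlar} with a self-adjoint element gives a weighted identity.

\begin{lemma}\label{lem weighted}
Let $Q$ be a Cotlar projection and let $w=w^*\in\M_0$.
Then, for every $\eta\in\Hh$,
\begin{equation}\label{equ weighted}
    \tau\bigl(P(\eta)wP(\eta)^*\bigr)+\tau\bigl(\eta\,PQ(w)\,\eta^*\bigr)
    =2\re\tau\Bigl(P(\eta)\bigl(P(w)+\tfrac12E(w)\bigr)\eta^*\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Both sides are continuous in $\eta$, so assume $\eta\in\M_0$.
Apply \eqref{equ cotlar} with $x=\eta^*$ and $y=\eta$, multiply by $w$, and take the trace.
By \eqref{equ transpose} and $Q(\eta^*)=P(\eta)^*$, we obtain
\begin{align*}
    \tau(\eta^*\eta\,PQ(w))
    ={}&\tau(P(\eta)^*\eta\,Q(w))+\tau(\eta^*P(\eta)P(w))\\
    &-\tau(P(\eta)^*P(\eta)w)+\tau(P(\eta)^*P(\eta)E(w)).
\end{align*}
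The first two terms on the right are complex conjugates.
The last term is real.
It equals $\tau(\eta^*P(\eta)E(w))$, because the projection $P$ commutes with $R_{E(w)}$.
\end{proof}

\section{Weak type estimates}
\label{sec weak}

Throughout this section, $Q$ is a Cotlar projection and $P$ is its opposite.

\subsection{An intertwiner attached to a positive element}

Fix a nonzero positive element $y\in\M_0$.
Define elements of $\M$ by
\begin{equation}\label{equ data}
\begin{gathered}
    \zeta=1+y,\qquad w=\zeta^2,\qquad k=\tfrac12E(w),\\
    a=\zeta^{-1}(P(w)+k),\qquad c=a^*a-PQ(w).
\end{gathered}
\end{equation}
Let $Y=R_\zeta P-R_a^*$.
This is a bounded operator on $\Hh$, and
\begin{equation*}
    Y\eta=P(\eta)\zeta-\eta a^*,
    \qquad
    Y^*\eta=P(\eta\zeta)-\eta a.
\end{equation*}
The coefficient $a$ has been chosen so that
\begin{equation}\label{equ Y-zeta}
    Y^*\zeta=-k.
\end{equation}
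We first show that $Y^*Y$ belongs to the commutant of $\M$.

\begin{lemma}\label{lem commutant}
We have $Y^*Y=R_c$. In particular, $c\geqslant0$.
\end{lemma}

\begin{proof}
For $\eta\in\Hh$,
\begin{equation*}
    \|Y\eta\|_2^2=\tau(P(\eta)wP(\eta)^*)-2\re\tau(P(\eta)\zeta a\eta^*)+\tau(\eta a^*a\eta^*).
\end{equation*}
Since $\zeta a=P(w)+\frac12E(w)$, Lemma~\ref{lem weighted} shows that the first two terms add up to $-\tau(\eta\,PQ(w)\,\eta^*)$.
Hence $\|Y\eta\|_2^2=\langle R_c\eta,\eta\rangle$.
\end{proof}

The next identity recovers $Y^*Y$ from the values of $Y^*$ at two vectors.

\begin{lemma}\label{lem trace-identity}
Let $u=Y^*1$ and $v=Y^*Q(y)$. Then $u,v\in\M$ and
\begin{equation*}
    c=u^*u-v-v^*-E(Q(y)P(y))\leqslant u^*u-v-v^*.
\end{equation*}
\end{lemma}

\begin{proof}
We have $u=P(y)-a$, $v=P(Q(y)\zeta)-Q(y)a$ and $P(y)^*=Q(y)$.
Therefore
\begin{equation*}
    u^*u-v-v^*=a^*a+Q(y)P(y)-P(Q(y)\zeta)-Q(\zeta P(y)).
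\end{equation*}
Apply \eqref{equ cotlar} to the product $w=\zeta\zeta$, noting that $Q(\zeta)=Q(y)$ and $P(\zeta)=P(y)$.
The right-hand side becomes $a^*a-PQ(w)+E(Q(y)P(y))$.
The inequality holds because $Q(y)P(y)\geqslant0$.
\end{proof}

\begin{remark}
We explain how these lemmas arise from \cite{MSW}; this is not needed for the proofs.
Let $\M=\M_1*\M_2$, $\B=\mathbb C$ and $Q=L_1$.
Then $E$ is the rank-one projection onto $\mathbb C1$.
The projection $P$ commutes with $\M_2$, and $P+E$ commutes with $\M_1$.
Let $U$ be the reflection of $\Hh$ in the hyperplane $\zeta^\perp$.
Equation \eqref{equ Y-zeta} says that $UY=Y+R_\zeta E$, and so
\begin{equation*}
    (UxU)Y=Yx\quad(x\in\M_1),\qquad xY=Yx\quad(x\in\M_2).
\end{equation*}
Thus $Y$ intertwines the standard representation with a finite-rank perturbation of it, as in \cite[Section~4.2]{MSW}.
This accounts for Lemma~\ref{lem commutant}.
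The equality in Lemma~\ref{lem trace-identity} can be written as
\begin{equation*}
    \tau(xc)=\operatorname{Tr}\bigl(YR_xY^*(E+Q-UQU)\bigr)\qquad(x\in\M).
\end{equation*}
It is the counterpart of the identity $\varphi(Y^*Y)=\varphi(YY^*)$ for the tracial functional of \cite[Section~2.3]{MSW}.
\end{remark}

\subsection{Graph normalization and the endpoint estimate}

We now normalize $Y$ as in \cite[Section~4.3]{MSW}.
Lemma~\ref{lem trace-identity} will show that the normalizing factor is bounded outside a projection whose trace is at most a multiple of $\|y\|_2^2$.

\begin{lemma}\label{lem normalization}
With the notation of \eqref{equ data}, let $\delta=\|y\|_2^2$. Then
\begin{equation*}
    \mu_{13\delta}(P(y^2))\leqslant20,
    \qquad
    \mu_{18\delta}(PQ(y^2))\leqslant86.
\end{equation*}
\end{lemma}

\begin{proof}
Since $0\leqslant k\leqslant1+E(y^2)$, \eqref{equ chebyshev} gives
\begin{equation}\label{equ easy}
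    \mu_\delta(k)\leqslant2,\quad
    \mu_\delta(\zeta)\leqslant2,\quad
    \mu_\delta(P(y))\leqslant1,\quad
    \mu_\delta(PQ(y))\leqslant1.
\end{equation}
Let $d=(1+c)^{1/2}$.
By Lemma~\ref{lem commutant}, $V=YR_{d^{-1}}$ is a contraction.
Let $\beta_1=V^*y$ and $\beta_2=V^*Q(y)$.
These are elements of $\M$ with $\|\beta_i\|_2^2\leqslant\delta$.
By \eqref{equ Y-zeta} and $1=\zeta-y$,
\begin{equation*}
    u=-k-\beta_1d,\qquad v=\beta_2d.
\end{equation*}
Hence $u^*u\leqslant2k^2+2d\beta_1^*\beta_1d$ and $-v-v^*\leqslant1+d\beta_2^*\beta_2d$.
Lemma~\ref{lem trace-identity} gives
\begin{equation*}
    d^2\leqslant2+2k^2+dgd,
    \qquad\text{where}\quad g=2\beta_1^*\beta_1+\beta_2^*\beta_2.
\end{equation*}
Let $g_0=g\chi_{(1/2,\infty)}(g)$.
Since $\tau(g)\leqslant3\delta$, the support of $g_0$ has trace at most $6\delta$, so $\mu_{6\delta}(dg_0d)=0$.
Substituting $g\leqslant\frac12+g_0$ and absorbing $\frac12d^2$ into the left-hand side, we obtain
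\begin{equation*}
    d^2\leqslant4+4k^2+2dg_0d.
\end{equation*}
By \eqref{equ mu} and \eqref{equ easy}, $\mu_{7\delta}(d^2)\leqslant20$.
In particular, $\mu_{7\delta}(d)\leqslant5$ and $\mu_{7\delta}(c)\leqslant20$.

Since $a=P(y)-u=P(y)+k+\beta_1d$, it follows that
\begin{equation*}
    \mu_{10\delta}(a)\leqslant\mu_\delta(P(y))+\mu_\delta(k)+\mu_\delta(\beta_1)\mu_{7\delta}(d)\leqslant8.
\end{equation*}
Finally, $w=1+2y+y^2$ and \eqref{equ data} give
\begin{equation*}
    P(y^2)=\zeta a-k-2P(y),
    \qquad
    PQ(y^2)=a^*a-c-2PQ(y).
\end{equation*}
By \eqref{equ mu} and \eqref{equ easy}, $\mu_{13\delta}(P(y^2))\leqslant16+2+2$ and $\mu_{18\delta}(PQ(y^2))\leqslant64+20+2$.
\end{proof}

Scaling turns this into a weak type inequality, which holds for the composition $PQ$ as well.

\begin{proposition}\label{prop weak}
There is a universal constant $C_0$ such that, for every Cotlar projection $Q$ and every $T\in\{P,Q,PQ\}$,
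\begin{equation*}
    \|Tx\|_{1,\infty}\leqslant C_0\|x\|_1\qquad(x\in\Hh).
\end{equation*}
\end{proposition}

\begin{proof}
Let $T=P$ or $T=PQ$, and let $x=y^2$ with $y\in\M_0$ positive and nonzero.
Lemma~\ref{lem normalization}, applied to $t^{1/2}y$, gives $\mu_{18t\|x\|_1}(Tx)\leqslant86/t$ for all $t>0$.
Hence
\begin{equation*}
    \|Tx\|_{1,\infty}\leqslant1548\|x\|_1.
\end{equation*}
By Kaplansky's density theorem, the elements $y^2$ with $y=z^2$ and $z=z^*\in\M_0$ are $\|\cdot\|_2$-dense in the positive cone of $\Hh$.
Since $T$ is bounded on $\Hh$, \eqref{equ mu} extends the estimate to all positive $x\in\Hh$.
A general $x\in\Hh$ has the form $\sum_{l=0}^3\mathbf i^lx_l$ with $x_l\geqslant0$ and $\|x_l\|_1\leqslant\|x\|_1$.
By \eqref{equ mu}, the assertion holds with $C_0=16\cdot1548$.
The case $T=Q$ follows by taking adjoints.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
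First let $T=\sum_{n\geqslant1}2^{-n}Q_n$, where each $Q_n$ is a Cotlar projection.
For $s>0$ and $N\geqslant1$, split $s$ into the parts $s/(n(n+1))$ for $n\leqslant N$ and the remainder $s/(N+1)$.
By \eqref{equ mu} and Proposition~\ref{prop weak},
\begin{equation*}
    \mu_s(Tx)\leqslant\frac{C_0\|x\|_1}{s}\sum_{n=1}^N\frac{n(n+1)}{2^n}
    +\Bigl(\frac{N+1}{s}\Bigr)^{1/2}\frac{\|x\|_2}{2^N}.
\end{equation*}
Letting $N\to\infty$ gives $\|Tx\|_{1,\infty}\leqslant8C_0\|x\|_1$.

(i) If $0\leqslant\varepsilon_j\leqslant1$ for all $j$, binary expansion and Lemma~\ref{lem examples} show that $H_\varepsilon$ has the above form.
A general $H_\varepsilon$ is a combination of four such operators with coefficients $\pm1,\pm\mathbf i$.

(ii) The function $m$ is constant on $G_0$, and a constant symbol gives a multiple of the identity.
After subtracting this constant and rescaling, we may assume that $|m|\leqslant1$ and that $m$ vanishes on $G_0$.
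For every function $f\colon\mathbb C\to\mathbb C$, the symbol $f\circ m$ again satisfies the Cotlar identity.
We may therefore decompose $m$ as in (i) and apply Lemma~\ref{lem examples}.
\end{proof}

Interpolation now gives the order of growth of the $L^p$ norms.

\begin{corollary}\label{cor Lp}
There is a universal constant $C'$ such that
\begin{equation*}
    \|H_\varepsilon\colon L^p(\M)\to L^p(\M)\|_{\mathrm{cb}}\leqslant C'\frac{p^2}{p-1}\qquad(1<p<\infty).
\end{equation*}
This order is optimal as $p\to1$ and as $p\to\infty$.
\end{corollary}

\begin{proof}
For $x\in\M$ and $t>0$, let $e_t=\chi_{(t,\infty)}(|x|)$.
Writing $x=xe_t+x(1-e_t)$, we get
\begin{equation*}
    \tau(\chi_{(2t,\infty)}(|H_\varepsilon x|))\leqslant Ct^{-1}\tau(|x|e_t)+t^{-2}\tau(|x|^2(1-e_t)).
\end{equation*}
Integration against $t^{p-1}\,dt$ bounds the norm for $1<p\leqslant3/2$.
Complex interpolation and duality give the remaining values of $p$.
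Since $M_n(\M)$ is the free product of the algebras $M_n(\M_j)$ over $M_n(\B)$, the same bound holds for the completely bounded norm.
For optimality, restrict $L_1-L_2$ on $\mathcal L(\mathbb Z_2*\mathbb Z_2)$ to the infinite cyclic subgroup of index two, where it is a unimodular multiple of the classical Hilbert transform.
\end{proof}

\section{Boundary realizations}
\label{sec boundary}

In this section, $\M=\mathcal L(\Gamma)$, and $\mathsf A$ is the set of free generators of $\Gamma$ and their inverses.
For $a\in\mathsf A$, let $q_a$ and $\one_a$ be the indicator functions of the words beginning with $a$ in $\Gamma$ and in $\partial\Gamma$, respectively.
If $g$ is not the identity, then either $gh$ has the same first letter as $g$, or $h$ begins with $g^{-1}$.
Hence $q_a$ satisfies \eqref{equ symbol} with $G_0$ trivial, and $Q_a=T_{q_a}$ is a Cotlar projection.
Its opposite $P_a$ has symbol $g\mapsto q_a(g^{-1})$.

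The translates of the functions $\one_a$ span a dense subspace of $C(\partial\Gamma)$.
Thus, $\Psi\in\mathcal C_\pi$ is determined by the operators $\Psi(\one_a)$.
The action on $\partial\Gamma$ is amenable, so its full and reduced crossed products coincide \cite[Sections~4.3 and~5.1]{BO}.
In particular, every representation of $C(\partial\Gamma)\rtimes\Gamma$ restricts to a tempered representation of $\Gamma$.

\subsection{Densities of matrix coefficients}

We use two results of Haagerup \cite{Haa}.
An element $x$ supported on words of length $l$ satisfies $\|x\|\leqslant(l+1)\|x\|_2$.
For $0<t<1$, the map $\lambda(g)\mapsto t^{|g|}\lambda(g)$ extends to a normal unital completely positive map on $\M$.
By the first result, it also extends to a bounded map from $L^2(\M)$ into $C_r^*(\Gamma)$.

Fix $t_n\in(0,1)$ with $t_n\to1$, and let $\sigma$ be a tempered representation of $\Gamma$.
The formula $\Phi_n(\lambda(g))=t_n^{|g|}\sigma(g)$ then defines a bounded map $\Phi_n\colon L^2(\M)\to B(\Hh_\sigma)$ which is unital and completely positive on $\M$.
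For $\xi,\eta\in\Hh_\sigma$, let
\begin{equation}\label{equ density}
    h_n(\xi,\eta)=\sum_{g\in\Gamma}t_n^{|g|}\langle\sigma(g^{-1})\xi,\eta\rangle\lambda(g).
\end{equation}
By duality, the part of this sum on words of length $l$ has $L^2$-norm at most $t_n^l(l+1)\|\xi\|\|\eta\|$.
The series, grouped by length, therefore converges in operator norm, and so do its images under $P_a$, $Q_a$ and $P_bQ_a$.
We have
\begin{equation}\label{equ pairing}
    \tau(xh_n(\xi,\eta))=\langle\Phi_n(x)\xi,\eta\rangle\qquad(x\in L^2(\M)).
\end{equation}
Consequently, $\|h_n(\xi,\eta)\|_1\leqslant\|\xi\|\|\eta\|$, $h_n(\xi,\xi)\geqslant0$ and $h_n(\xi,\eta)^*=h_n(\eta,\xi)$.
Also, $h_n(\xi,\eta)=0$ if $\xi$ and $\eta$ lie in orthogonal invariant subspaces.

A representation of the crossed product imposes a linear relation on the Hilbert transforms of these densities.

\begin{lemma}\label{lem boundary-identity}
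Let $\sigma$ be a unital representation of $C(\partial\Gamma)\rtimes\Gamma$, and write $\one_a$ for $\sigma(\one_a)$.
For $\xi,\eta\in\Hh_\sigma$ and $a,b\in\mathsf A$,
\begin{equation}\label{equ boundary-identity}
\begin{aligned}
    P_bQ_ah_n(\xi,\eta)={}&P_bh_n(\one_a\xi,\eta)+\bigl(P_ah_n(\one_b\eta,\xi)\bigr)^*\\
    &-h_n(\one_a\xi,\one_b\eta)+\langle\one_a\xi,\one_b\eta\rangle1.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
We compare Fourier coefficients.
At the identity, both sides have coefficient zero.
For any other $g\in\Gamma$ and any $z\in\partial\Gamma$, either $gz$ has the same first letter as $g$, or $z$ begins with $g^{-1}$.
Hence $(\one_a(gz)-q_a(g))(\one_b(z)-q_b(g^{-1}))=0$, and covariance gives
\begin{equation*}
    \bigl\langle\sigma(g^{-1})(\one_a-q_a(g))\xi,\,(\one_b-q_b(g^{-1}))\eta\bigr\rangle=0.
\end{equation*}
Since $(P_ah_n(\one_b\eta,\xi))^*=Q_ah_n(\xi,\one_b\eta)$, this is the equality of the coefficients at $g$.
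\end{proof}

\subsection{Tails}

The Hilbert transform of a singular measure on the line has a distribution function of order $1/t$ at infinity, and this tail remembers the measure; see \cite{Pol}.
We use Theorem~\ref{thm main} to define a similar object for matrix coefficients.

Fix a free ultrafilter $\omega$ on $\mathbb N$.
For a sequence $y=(y_n)$ in $\M$ with $\sup_n\|y_n\|_{1,\infty}<\infty$, let
\begin{equation*}
    m_y(s)=\lim_{n\to\omega}\mu_s(y_n),
    \qquad
    N(y)=\limsup_{s\to0}s\,m_y(s)\leqslant\lim_{n\to\omega}\|y_n\|_{1,\infty}.
\end{equation*}
By \eqref{equ mu}, $N(y+y')\leqslant N(y)/\theta+N(y')/(1-\theta)$ for $0<\theta<1$.
Optimizing in $\theta$ shows that $N^{1/2}$ is subadditive.
Let $\mathcal T$ be the space of these sequences modulo those with $N(y)=0$, with the metric induced by $N^{1/2}$.
It is a $C_r^*(\Gamma)$-bimodule with involution, and
\begin{equation*}
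    N(xyx')\leqslant\|x\|\|x'\|N(y),\qquad N(y^*)=N(y).
\end{equation*}

For $0<s<1$, the functions $r\mapsto\mu_r(y_n)$ are monotone and uniformly bounded on $[s,1]$.
Their Riemann sums converge uniformly in $n$, and hence
\begin{equation}\label{equ integral}
    \lim_{n\to\omega}\int_s^1\mu_r(y_n)^p\,dr=\int_s^1m_y(r)^p\,dr\qquad(p=1,2).
\end{equation}
If $(y_n)$ is bounded in $L^1(\M)$, then $m_y$ is integrable and nonincreasing, so $s\,m_y(s)\to0$.
Thus, \emph{every $L^1$-bounded sequence is zero in $\mathcal T$}.

For a tempered representation $\sigma$, define the \emph{tail maps} by
\begin{equation*}
    X_a(\xi,\eta)=\bigl(P_ah_n(\xi,\eta)\bigr)_n\in\mathcal T
    \qquad(a\in\mathsf A,\ \xi,\eta\in\Hh_\sigma).
\end{equation*}

\begin{lemma}\label{lem module}
The map $X_a$ is well defined and sesquilinear, and it satisfies $N(X_a(\xi,\eta))\leqslant C_0\|\xi\|\|\eta\|$.
Moreover,
\begin{equation}\label{equ module}
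    X_a(\sigma(x)\xi,\eta)=xX_a(\xi,\eta)\qquad(x\in C_r^*(\Gamma)).
\end{equation}
\end{lemma}

\begin{proof}
The first assertions follow from Proposition~\ref{prop weak}.
They also show that both sides of \eqref{equ module} are continuous in $x$, so we may take $x=\lambda(g)$.
The Schwarz inequality for $\Phi_n$ gives
\begin{equation*}
    \|\Phi_n(z\lambda(g))-\Phi_n(z)\Phi_n(\lambda(g))\|\leqslant(1-t_n^{2|g|})^{1/2}\|z\|\qquad(z\in\M).
\end{equation*}
By \eqref{equ pairing}, $\|h_n(\sigma(g)\xi,\eta)-\lambda(g)h_n(\xi,\eta)\|_1\to0$.
By Proposition~\ref{prop weak}, $X_a(\sigma(g)\xi,\eta)$ is therefore represented by the sequence $P_a(\lambda(g)h_n(\xi,\eta))$.
The operator $P_a\lambda(g)-\lambda(g)P_a$ annihilates all words of length greater than $|g|$.
It thus depends on finitely many Fourier coefficients and is bounded for $\|\cdot\|_1$.
Its values at $h_n(\xi,\eta)$ form an $L^1$-bounded sequence, which is zero in $\mathcal T$.
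\end{proof}

\subsection{Vanishing and nonvanishing tails}

From now on, $\pi$ is an irreducible tempered representation of $\Gamma$.
When the tails vanish, the weighted identity \eqref{equ weighted} determines the boundary realization.

\begin{proposition}\label{prop unique}
If $X_a=0$ on $\Hh_\pi\times\Hh_\pi$ for every $a\in\mathsf A$, then $\mathcal C_\pi$ has at most one element.
\end{proposition}

\begin{proof}
Fix $a\in\mathsf A$ and a unit vector $\xi\in\Hh_\pi$.
Write $P=P_a$, $Q=Q_a$ and $h_n=h_n(\xi,\xi)$, and let $\Phi_n$ be the maps associated with $\pi$.
Let $\Psi\in\mathcal C_\pi$ and $\kappa=\Psi(\one_a)\xi$.
We claim that every projection $e\in\M$ satisfies
\begin{equation}\label{equ recover}
\begin{aligned}
    \|\Phi_n(P(e))\xi+\kappa\|^2\leqslant{}&\tau(1-e)^{1/2}\bigl(2\|P(h_n)e\|_2+1\bigr)\\
    &+\tau(eh_n(\kappa,\kappa))+\tau(1-e).
\end{aligned}
\end{equation}
By the norm convergence noted after \eqref{equ density}, the identity \eqref{equ weighted} holds for $w=h_n$.
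Take $\eta=e$ in it.
Since $\|P(e)\|_2=\|P(1-e)\|_2\leqslant\tau(1-e)^{1/2}$, we obt\begin{equation}\label{equ recover-1}
    \tau(P(e)h_nP(e)^*)+\tau(e\,PQ(h_n))\leqslant\tau(1-e)^{1/2}\bigl(2\|P(h_n)e\|_2+1\bigr).
\end{equation}
The Schwarz inequality gives $\|\Phi_n(x)\xi\|^2\leqslant\tau(xh_nx^*)$ for $x\in\M$, and by continuity for $x\in L^2(\M)$.
The first term in \eqref{equ recover-1} is thus at least $\|\Phi_n(P(e))\xi\|^2$.

To estimate the second term, regard $\Hh_\pi$ as a subspace of the realization corresponding to $\Psi$.
Then $\kappa$ is the component of $\one_a\xi$ in $\Hh_\pi$.
Hence $h_n(\one_a\xi,\xi)=h_n(\kappa,\xi)$ and $h_n(\one_a\xi,\one_a\xi)\geqslant h_n(\kappa,\kappa)$.
By \eqref{equ transpose} and \eqref{equ pairing},
\begin{equation*}
    \tau(e\,Ph_n(\kappa,\xi))=\tau(P(e)^*h_n(\kappa,\xi))=\langle\kappa,\Phi_n(P(e))\xi\rangle.
\end{equation*}
Lemma~\ref{lem boundary-identity}, with $b=a$ and $\eta=\xi$, now gives
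\begin{align*}
    \tau(e\,PQ(h_n))-2\re\langle\kappa,\Phi_n(P(e))\xi\rangle
    &=\tau\bigl((1-e)h_n(\one_a\xi,\one_a\xi)\bigr)-\tau(1-e)\|\one_a\xi\|^2\\
    &\geqslant\|\kappa\|^2-\tau(eh_n(\kappa,\kappa))-\tau(1-e).
\end{align*}
Together with \eqref{equ recover-1}, this proves \eqref{equ recover}.

We next choose $e$.
Fix $0<s<1$ and let $f_n=\chi_{[0,1/s]}(h_n(\kappa,\kappa))$, so that $\tau(1-f_n)\leqslant s$.
Let $b\in\M_+$ be the weak-operator limit along $\omega$ of the bounded sequence $f_nh_n(\kappa,\kappa)$.
By \eqref{equ pairing}, the functional $x\mapsto\tau(xb)$ on $C_r^*(\Gamma)$ is dominated by $x\mapsto\langle\pi(x)\kappa,\kappa\rangle$.
Since $\pi$ is irreducible, the first functional is a multiple of the second.
If $b\neq0$, then $\pi$ would be a subrepresentation of the regular representation.
This is impossible, because $\M'$ has no minimal projections.
Hence
\begin{equation}\label{equ singular}
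    \lim_{n\to\omega}\tau(f_nh_n(\kappa,\kappa))=0.
\end{equation}
Let $y_n=P(h_n)$ and $p_n=\chi_{[0,\mu_s(y_n)]}(|y_n|)$.
Then $\tau(1-p_n)\leqslant s$, and \eqref{equ integral} gives
\begin{equation*}
    \lim_{n\to\omega}s\|y_np_n\|_2^2\leqslant s^2m_y(s)^2+s\int_s^1m_y(r)^2\,dr=:\rho(s).
\end{equation*}
The assumption $X_a(\xi,\xi)=0$ means that $m_y(r)=o(1/r)$ as $r\to0$.
Therefore $\rho(s)\to0$ as $s\to0$.

Now let $\Psi'\in\mathcal C_\pi$, and define $\kappa'$ and $f_n'$ in the same way.
Apply \eqref{equ recover} to both $\kappa$ and $\kappa'$ with $e=p_n\wedge f_n\wedge f_n'$.
The vector $\Phi_n(P(e))\xi$ is the same in the two inequalities, and $\tau(1-e)\leqslant3s$.
Taking the limit along $\omega$ and using \eqref{equ singular}, we get
\begin{equation*}
    \|\kappa-\kappa'\|^2\leqslant4\bigl(2\sqrt{3\rho(s)}+\sqrt{3s}+3s\bigr).
\end{equation*}
Letting $s\to0$ gives $\kappa=\kappa'$.
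Since $a$ and $\xi$ were arbitrary, $\Psi=\Psi'$.
\end{proof}

When some tail is nonzero, the module property \eqref{equ module} limits the size of a boundary realization.

\begin{proposition}\label{prop complement}
Suppose that $X_a\neq0$ on $\Hh_\pi\times\Hh_\pi$ for some $a\in\mathsf A$.
Then, for every boundary realization $(\sigma,\iota)$ of $\pi$, the representation of $\Gamma$ on $\K=\Hh_\sigma\ominus\iota\Hh_\pi$ is zero or irreducible.
\end{proposition}

\begin{proof}
Identify $\Hh_\pi$ with its image, and let $C_a\colon\Hh_\pi\to\K$ be the off-diagonal corner of $\one_a$.
If $\xi\in\Hh_\pi$ and $\eta\in\K$, the left-hand side of \eqref{equ boundary-identity} is zero.
The last two terms on the right are bounded in $L^1(\M)$.
Passing to $\mathcal T$, we obtain
\begin{equation}\label{equ symmetry}
    X_b(C_a\xi,\eta)=-X_a(C_b^*\eta,\xi)^*\qquad(a,b\in\mathsf A).
\end{equation}
Since $\Hh_\pi$ is cyclic for $\sigma(C(\partial\Gamma))$, the vectors
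\begin{equation}\label{equ total}
    \sigma(g)C_a\xi\qquad(g\in\Gamma,\ a\in\mathsf A,\ \xi\in\Hh_\pi)
\end{equation}
span a dense subspace of $\K$.

Suppose that $\K=\K_1\oplus\K_2$, where both summands are nonzero and $\Gamma$-invariant.
Neither is orthogonal to all the vectors \eqref{equ total}.
Hence there are $\eta_i\in\K_i$ and $b_i\in\mathsf A$ such that $\zeta_i=C_{b_i}^*\eta_i\neq0$ for $i=1,2$.
By Kadison's transitivity theorem \cite{Kad}, $\pi(C_r^*(\Gamma))\zeta=\Hh_\pi$ for every nonzero $\zeta\in\Hh_\pi$.
Choose $x\in C_r^*(\Gamma)$ with $\pi(x)\zeta_1=\zeta_2$.
By \eqref{equ module} and \eqref{equ symmetry},
\begin{equation*}
    X_{b_2}(C_a\xi,\eta_2)=-X_a(\zeta_2,\xi)^*=-X_a(\zeta_1,\xi)^*x^*=X_{b_1}(C_a\xi,\eta_1)x^*.
\end{equation*}
Lemma~\ref{lem module} extends this equality to the vectors \eqref{equ total} and then to their closed span:
\begin{equation*}
    X_{b_2}(\kappa,\eta_2)=X_{b_1}(\kappa,\eta_1)x^*\qquad(\kappa\in\K).
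\end{equation*}
The left-hand side vanishes on $\K_1$ and the right-hand side vanishes on $\K_2$.
Hence both vanish on $\K$.
By \eqref{equ symmetry}, $X_a(\zeta_2,\xi)=0$ for all $a\in\mathsf A$ and $\xi\in\Hh_\pi$.
Transitivity and \eqref{equ module} now show that every $X_a$ vanishes on $\Hh_\pi\times\Hh_\pi$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm boundary}]
By Arveson's extension theorem \cite{Arv}, $\pi$ extends from $C_r^*(\Gamma)$ to a unital completely positive map on $C(\partial\Gamma)\rtimes\Gamma$.
The group lies in the multiplicative domain of this map, so its restriction to $C(\partial\Gamma)$ belongs to $\mathcal C_\pi$.
Thus $\mathcal C_\pi\neq\varnothing$.
If $\mathcal C_\pi$ is a single point, then (i) or (ii) holds.

Suppose that $\Psi_1,\Psi_2\in\mathcal C_\pi$ are distinct, and let $\Psi_3\in\mathcal C_\pi$ be arbitrary.
Let $(\sigma,\iota)$ be the realization corresponding to $\frac13(\Psi_1+\Psi_2+\Psi_3)$.
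By Propositions~\ref{prop unique} and~\ref{prop complement}, $\sigma|_\Gamma$ is a direct sum of at most two irreducible representations.
Let $\mathcal D$ be the commutant of $\sigma(C(\partial\Gamma)\rtimes\Gamma)$.
By cyclicity, $T\mapsto T\iota$ embeds $\mathcal D$ in the space of $\Gamma$-intertwiners from $\Hh_\pi$ to $\Hh_\sigma$.
Hence $\dim\mathcal D\leqslant2$.

By Arveson's Radon--Nikodym theorem \cite[Theorem~1.4.2]{Arv}, for $i=1,2,3$ there is a unique positive operator $T_i$ commuting with $\sigma(C(\partial\Gamma))$ such that
\begin{equation*}
    \Psi_i(f)=\iota^*T_i\sigma(f)\iota\qquad(f\in C(\partial\Gamma)).
\end{equation*}
Uniqueness and the equivariance of $\Psi_i$ imply $T_i\in\mathcal D$.
Since $\Psi_1\neq\Psi_2$ and both are unital, $\mathcal D\neq\mathbb C$.
Thus $\mathcal D$ is spanned by two nonzero projections $z_+$ and $z_-$ with sum $1$.
The intertwiners $z_\pm\iota$ are nonzero, and both spaces $z_\pm\Hh_\sigma$ must be irreducible under $\Gamma$.
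After normalization, $z_\pm\iota$ therefore define perfect realizations $\Psi_\pm$, and each $\Psi_i$ lies on the segment joining $\Psi_+$ and $\Psi_-$.

Since $\Psi_3$ was arbitrary, $\mathcal C_\pi$ is contained in the line through $\Psi_1$ and $\Psi_2$.
For a perfect realization, the operators $\Psi(\one_a)$ are projections, so $\Psi$ is an extreme point of $\mathcal C_\pi$.
It follows that $\mathcal C_\pi$ is the segment joining $\Psi_+$ and $\Psi_-$, and that there are no other perfect realizations.
This is (iii).
\end{proof}

We end with a consequence for the extension of pure states.

\begin{corollary}
Every pure state of $C_r^*(\Gamma)$ has at most two pure extensions to $C(\partial\Gamma)\rtimes\Gamma$.
\end{corollary}

\begin{proof}
Let $\pi$ be the GNS representation of the state, with cyclic vector $\xi$.
Each $\Psi\in\mathcal C_\pi$ defines an extension by $f\lambda(g)\mapsto\langle\Psi(f)\pi(g)\xi,\xi\rangle$.
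Every extension arises in this way, because its GNS representation is a boundary realization of $\pi$.
By Theorem~\ref{thm boundary}, the set of extensions is a point or a segment, so it has at most two extreme points.
\end{proof}

\end{document}
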